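\documentclass[english]{smfart}
\usepackage[english]{babel}
\usepackage{smfthm}
\usepackage{amssymb}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\NumberTheoremsAs{equation}

\title{Integral variations of Hodge structure with one accessory parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Variations de structure de Hodge enti\`eres \`a un param\`etre accessoire}

\begin{document}
\frontmatter

\begin{abstract}
By a theorem of Katz, a rigid local system on the punctured line with rational exponents is of geometric origin. We study the next case, that of index of rigidity zero on $\PP^1\setminus\{0,1,\infty\}$. For non-resonant exponents, the number of local systems which occur in an integral variation of Hodge structure is bounded by an absolute constant, with no restriction on the field of coefficients. For general rational exponents this number is zero. In particular, the local systems of geometric origin are not Zariski dense in the character variety of rank three of the thrice-punctured line.
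\end{abstract}

\begin{altabstract}
--- Nous \'etudions les syst\`emes locaux d'indice de rigidit\'e nul sur $\PP^1\setminus\{0,1,\infty\}$. \`A exposants non r\'esonants fix\'es, le nombre de ceux qui apparaissent dans une variation de structure de Hodge enti\`ere est born\'e par une constante absolue. Il est nul pour des exposants rationnels g\'en\'eraux.
\end{altabstract}

\subjclass{14D07, 32G20, 34M35, 11G50}
\keywords{Middle convolution, Katz algorithm, accessory parameter, Hodge theory, character variety}
\maketitle
\mainmatter

Katz's algorithm \cite{Kat96} shows that an irreducible rigid local system on a punctured projective line is of geometric origin as soon as the eigenvalues of its local monodromies are roots of unity. Dettweiler and Sabbah \cite{DS13}, and then Martin \cite{Mar18}, followed the Hodge invariants through this algorithm. Without rigidity, the local monodromies leave accessory parameters free. One would like to know how many values of these parameters give a local system of geometric origin, and whether there is any.

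\medskip

We treat the first case beyond Katz's on the curve $U=\PP^1\setminus\{0,1,\infty\}$, namely index of rigidity zero. Up to Katz's operations, there are three such spectral types with coprime multiplicities \cite{Kos01}. We fix one of them, that is, a triple
$$(k_1,k_2,k_3)=(3,3,3),\quad(2,4,4)\quad\text{or}\quad(2,3,6),\qquad r=k_3,$$
and we consider local systems of rank $r$ whose $i$-th local monodromy is semisimple, with eigenvalues $\xi_{i1},\dots,\xi_{ik_i}$ of multiplicity $r/k_i$. Up to a twist of rank one, the eigenvalues form a point $q$ of a torus $T$ of dimension $n=6$, $7$ or $8$, and the local systems form an affine surface $M_q$. We call $q$ \emph{non-resonant} if no root of $E_n$ takes the value $1$ at $q$ (see \S\ref{11}). For $r=3$, this means that the eigenvalues at each point are distinct and that no product $\xi_{1a}\xi_{2b}\xi_{3c}$ equals $1$.

\medskip

We call a local system an \emph{integral variation} if it can be defined over the ring of algebraic integers and all its Galois conjugates underlie polarizable complex variations of Hodge structure. The direct factors of polarizable $\Z$-variations have this property \cite{Del87}, hence so do the local systems of geometric origin. The local eigenvalues of an integral variation are roots of unity, by the theorems of Borel and Kronecker.

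\begin{theo}\label{theo1}
There is a constant $D$ such that, for every non-resonant $q\in T$, the surface $M_q$ contains at most $D$ integral variations.
\end{theo}

Deligne's finiteness theorem \cite{Del87} applies when the degree of the field of coefficients is bounded. Here nothing is assumed about that field, and the theorem shows that the traces generate an extension of degree at most $D$ of the cyclotomic field $\Q(q)$. Some hypothesis on $q$ is necessary: the finite quotients of the Euclidean triangle group give infinitely many integral variations over one resonant point.

\medskip

We also describe the exponents which occur. A \emph{torsion coset} is the translate of a subtorus by a point of finite order.

\begin{theo}\label{theo2}
There is a finite union $\Sigma\subset T$ of torsion cosets such that, for non-resonant $q$, the surface $M_q$ contains an integral variation if and only if $q$ is a torsion point of $\Sigma$.
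\end{theo}

\begin{theo}\label{theo3}
We have $\Sigma\neq T$. Consequently, the local eigenvalues of an integral variation of the given spectral type satisfy one of finitely many non-trivial multiplicative relations.
\end{theo}

Thus Katz's theorem fails for almost all exponents as soon as one accessory parameter appears. For instance, a Fuchsian equation of order three with three singular points and general rational exponents is not of geometric origin for any value of its accessory parameter, even if apparent singularities are allowed. The Dotsenko--Fateev equation, whose exponents satisfy two relations \cite{HOSY23}, illustrates the exceptions.

\medskip

It follows that \emph{the local systems of geometric origin are not Zariski dense in the character variety of rank three of $U$}. Density was conjectured by Budur and Wang \cite{BW20} and by Esnault and Kerz \cite{EK23}, and it does hold on $U$ in rank two. Landesman and Litt \cite{LL24} disproved the conjecture on very general curves, and Lam \cite{Lam22} gave further counterexamples in rank two. These results concern curves with moduli, whereas $U$ has none.

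\medskip

The proofs use the compact components of real character varieties studied by Deroin and Tholozan \cite{DT19} and by Wu \cite{Wu25}. They also use the idea, due to Lam, Landesman and Litt \cite{LLL23}, of making a variation unitary by middle convolution. In our situation the convolutions needed depend on the Galois conjugate, so we do not obtain a finite monodromy group. We show instead that middle convolution preserves the modulus of certain determinants of traces, to which we apply the product formula in the manner of Fekete \cite{Fek23}.

\section{Middle convolution and the Hodge locus}
\numberwithin{equation}{section}

\subsection{Local data and moduli}\label{11}

We write $\pi_1(U)=\langle g_1,g_2,g_3\mid g_1g_2g_3=1\rangle$, where $g_3$ is the loop at infinity, and we identify local systems with representations.

\medskip
\noindent
\textbf{Classes.} Let $\Lambda$ be the lattice of integer vectors $m=(m_{ij})$, with $1\le i\le3$ and $1\le j\le k_i$, such that $\rk m:=\sum_jm_{ij}$ does not depend on $i$. We set
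$$(m,m')=\sum_{i,j}m_{ij}m'_{ij}-\rk m\cdot\rk m',\qquad \delta=(r/k_i)_{i,j}.$$
Since $\sum1/k_i=1$, this even form is positive semidefinite, with radical $\Z\delta$. The quotient $\Lambda/\Z\delta$ is the root lattice of $E_n$. A \emph{root} is an element $\beta\in\Lambda$ with $(\beta,\beta)=2$. The finite Weyl group $W$ is generated by the reflections in the roots $e_{ij}-e_{il}$ and $\alpha_0=e_{11}+e_{21}+e_{31}$ (see \cite{CB04}).

\medskip
\noindent
\textbf{Exponents.} We set $T=\Hom(\Lambda/\Z\delta,\C^*)$ and $q(m)=\prod\xi_{ij}^{m_{ij}}$. We always twist so that $\xi_{11}=\xi_{21}=1$, and the $\xi_{ij}$ are then characters of $T$. The \emph{wall} $T_\beta=\{q(\beta)=1\}$ of a root $\beta$ is a subtorus, and $q$ is non-resonant if it lies on no wall. We say that $q$ is \emph{separated} if $\xi_{ij}\ne\xi_{il}$ for $j\neq l$. Every wall which is not of the form $\xi_{ij}=\xi_{il}$ is defined by a root with $0<\rk\beta<r$.

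Let $T_c\subset T$ be the compact torus and $T_c^\circ$ its non-resonant part. The components of $T_c^\circ$ are called \emph{alcoves}. The group $W$ is transitive on the walls and on the alcoves.

\medskip

Let $q$ be separated. A representation \emph{over $q$}, of any rank, is one in which each $g_i$ is diagonalizable with eigenvalues among the $\xi_{ij}$. Its \emph{class} $\beta\in\Lambda$ is the vector of multiplicities, and $q(\beta)=1$. For two such representations, $(\beta,\beta')$ is the Euler characteristic of the middle extension of $\Hom(V,V')$ to $\PP^1$. We use two standard facts about an irreducible $V$ of class $\beta$.
\begin{enumerate}
\item[(a)] We have $(\beta,\beta)\le2$. If $\rk\beta<r$, then $\beta$ is a root, and $V$ is rigid, hence determined by $\beta$ and $q$ \cite[\S1.1]{Kat96}.
\item[(b)] The product map from the three conjugacy classes to the special linear group is a submersion at $V$, and likewise for unitary groups. Hence the moduli space of class $\beta$ is smooth over $\{q(\beta)=1\}$ at $V$, of relative dimension $2-(\beta,\beta)$. If $V$ is unitary, it deforms to an irreducible unitary representation over all nearby points of $\{q(\beta)=1\}\cap T_c$.
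\end{enumerate}
By (a), all representations of class $\delta$ over a non-resonant point are irreducible. If $q$ lies on exactly one wall $T_\beta$, with $0<\rk\beta<r$, there is at most one reducible semisimple representation of class $\delta$ over $q$. Its two factors have classes $\beta$ and $\delta-\beta$.

\medskip
\noindent
\textbf{Moduli.} The ring of conjugation invariant functions on $\mathrm{GL}_r^2$ over $\Z$ is finitely generated \cite{Don92}. We choose generators which are permuted by duality. They embed the character variety of $U$ in an affine space $\A^N$, and a semisimple representation is integral if and only if its coordinates are algebraic integers. Let $M\subset T\times\A^N$ be the Zariski closure of the set of representations of class $\delta$ over non-resonant points, with fibres $M_q\subset\A^N$. We write $t_\gamma$ for the trace of $\gamma\in\pi_1(U)$.

A point of $M$ is \emph{real} if it is fixed by $V\mapsto\overline V{}^\vee$. By (b), near an irreducible real point over a separated $q$, the real locus is the product of a disc and an open subset of $T_c$. Near an irreducible unitary point, all real points are unitary, because the invariant Hermitian form varies continuously.

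\medskip
\noindent
\textbf{The Euclidean point.} Let $q_E\in T_c$ be given by $\xi_{ij}=\exp(2\pi\sqrt{-1}\,(j-1)/k_i)$. The representations over $q_E$ are those of the triangle group $\Gamma=\Z^2\rtimes\Z/r$. The representation induced from a unitary character of $\Z^2$ has class $\delta$. It is irreducible except for three orbits of characters, whose stabilizers have orders $k_1,k_2,k_3$. For the $i$-th orbit it splits as $\bigoplus_{j\in\Z/k_i}V_{ij}$. This accounts for all irreducible unitary representations of $\Gamma$.

Let $\beta_{ij}$ be the class of $V_{ij}$. Taking invariants in the cohomology of $\Z^2$, we see that for fixed $i$ the products $(\beta_{ij},\beta_{il})$ form the Cartan matrix of the affine diagram $\widetilde A_{k_i-1}$, and that classes with different $i$ are orthogonal. As $\sum(k_i-1)=n$, the $\beta_{ij}$ span $\Lambda\otimes\Q$. The functions $\arg q(\beta_{ij})$, subject only to the vanishing of their sum for each $i$, are coordinates on $T_c$ near $q_E$.

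Let $\Omega\subset T_c^\circ$ be the set of $q$ such that $M_q$ contains a unitary representation. It is closed in $T_c^\circ$, and open by (b), so it is a union of alcoves. By (b) again, it contains every alcove whose closure contains $q_E$.

\subsection{Middle convolution}\label{12}

The reflection in $e_{ij}-e_{il}$ is realized by renumbering the eigenvalues and twisting. The reflection in $\alpha_0$ is realized by the middle convolution $\mathrm{MC}_\lambda$ with $\lambda=\xi_{31}$. We recall its matrix form \cite{DR07}. On $V\oplus V$, set
$$G_1=\begin{pmatrix}\lambda g_1&g_2-1\\0&1\end{pmatrix},\qquad
G_2=\begin{pmatrix}1&0\\ \lambda(g_1-1)&\lambda g_2\end{pmatrix}.$$
Then $\mathrm{MC}_\lambda(V)$ is the quotient of $V\oplus V$ by the direct sum of $\ker(g_1-1)\oplus0$, of $0\oplus\ker(g_2-1)$, and of the space of invariants, which is isomorphic to $\ker(g_3-\lambda)$. On each of these three subspaces, $G_1$ and $G_2$ act by the scalars $1$ or $\lambda$. For non-resonant $q$, this construction is a bijection from $M_q$ onto the fibre over the reflected point.

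For each $w\in W$ we choose a word in these reflections, and obtain bijections $\Phi_w:M_q\to M_{wq}$. A \emph{positive word} is a word in $g_1$ and $g_2$ without inverses. Its length is denoted by $|\gamma|$, and the empty word is allowed.

\begin{lemm}\label{triang}
For every positive word $\gamma$, we have
$$\Phi_w^*t_\gamma=u_\gamma t_\gamma+\sum_{|\gamma'|<|\gamma|}a_{\gamma\gamma'}t_{\gamma'},$$
where the $\gamma'$ are positive words, $u_\gamma$ is a character of $T$, and $a_{\gamma\gamma'}\in\C[T]$.
\end{lemm}

\begin{proof}
The property is stable under composition and is clear for a twist. For $\mathrm{MC}_\lambda$, the matrix $G_i-1$ has only one non-zero row of blocks, the $i$-th one, say $(\rho_{i1},\rho_{i2})$. Each $\rho_{ij}$ is the sum of a scalar and of $g_j$ or $\lambda g_j$. Therefore
$$\tr\big((G_{i_1}-1)\cdots(G_{i_l}-1)\big)=\tr(\rho_{i_1i_2}\rho_{i_2i_3}\cdots\rho_{i_li_1})$$
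is a power of $\lambda$ times $\tr(g_{i_1}\cdots g_{i_l})$, plus a combination of traces of shorter words. By induction on $l$, the same holds for $\tr(G_{i_1}\cdots G_{i_l})$. Passing to the quotient subtracts a polynomial in $\lambda$, which is a multiple of the trace of the empty word.
\end{proof}

On $M$, each $g_i^{-1}$ is a polynomial in $g_i$ with coefficients in $\C[T]$. So the traces of positive words generate $\C[M]$ over $\C[T]$, and $\Phi_w$ extends to a morphism $M\to M$.

\subsection{Hodge invariants}\label{13}

Let $K\subset M$ be the set of semisimple representations which underlie a polarizable complex variation of Hodge structure. It consists of real points and lies over $T_c$. Unitary twists, and middle convolution with $|\lambda|=1$, preserve polarizable variations \cite{DS13,Mar18}. Hence $\Phi_w(K_q)=K_{wq}$ for $q\in T_c^\circ$.

\medskip
\noindent
\textbf{Compactness.} The Hodge filtration of an irreducible variation is unique up to a shift and has no gap \cite{Del87}. We normalize it so that the lowest Hodge index is $0$. Only finitely many period domains then occur in a given rank, and the period maps are uniformly Lipschitz for the Poincar\'e metric \cite{GS69}. So every sequence of variations of given rank has a subsequence whose monodromies and period maps, framed at a base point, converge to those of a variation. In particular $K$ is compact.

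\medskip
\noindent
\textbf{Degrees.} For an irreducible $x\in K$, let $d(x)$ be the integral over $U$ of the first Chern form of $F^1$ for the Hodge metric. Up to a positive constant, it is the squared $L^2$-norm of the Higgs field $\mathrm{gr}^1_F\to\mathrm{gr}^0_F\otimes\Omega^1$. Thus $d(x)>0$ unless $x$ is unitary.

\begin{lemm}\label{degree}
\textup{(i)} We have $d(x)\to0$ when $x$ tends to a unitary point of $K$.

\textup{(ii)} Let $x(s)$ be a path of irreducible points of $K$ over separated points $q(s)$. Then $d(x(s))$ is continuous, and there is $m\in\Lambda$, independent of $s$ and with $|m_{ij}|\le r$, such that $\exp(2\pi\sqrt{-1}\,d(x(s)))=q(s)(m)$.
\end{lemm}

\begin{proof}
The Higgs fields are uniformly bounded and $U$ has finite area, so the integral defining $d$ passes to the limit in a convergent sequence of variations. A variation with unitary monodromy has zero Higgs field, which gives (i). In (ii), compactness and uniqueness show that the variation depends continuously on $s$.

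Let $z$ be a coordinate on the upper half-plane which uniformizes the $i$-th cusp, and let $\pi(z)$ be the Hodge projector onto $F^1$. All the following estimates are in the Hodge norm at $z$ and are uniform in $s$. By the Lipschitz bound, $g_i$ is within $O(1/\mathrm{Im}\,z)$ of a unitary operator which commutes with $\pi(z)$. The spectral projectors $P_{ij}$ are polynomials in $g_i$ with bounded coefficients. So $P_{ij}\pi(z)$ is idempotent up to $O(1/\mathrm{Im}\,z)$, and its trace is close to an integer $m_{ij}$. By continuity, this integer depends neither on $z$ nor on $s$. (It is the sum of the local Hodge numbers $\nu^p_{\xi_{ij}}$ of \cite{DS13} for $p\ge1$.)

The holonomy of $\det F^1$ along a shrinking horocycle tends to $\prod_j\xi_{ij}^{m_{ij}}$. Stokes' formula gives the assertion, after possibly replacing $m$ by $-m$.
\end{proof}

\begin{lemm}\label{structure}
There is a constant $b$ such that, for every $q\in T_c^\circ$, the set $K_q$ is the disjoint union of a compact real surface $N_q$ without boundary and of at most $b$ points. We have $\Phi_w(N_q)=N_{wq}$. For $q\in\Omega$, the surface $N_q$ is the set of unitary points of $M_q$.
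\end{lemm}

\begin{proof}
The manifold $M_q$ is homeomorphic to a smooth moduli space $H$ of stable strongly parabolic Higgs bundles, and $K_q$ corresponds to the fixed points of $\C^*$ \cite{Sim90,Kon93,BB04}. There is no strictly semistable object, so $H$ does not change under a small perturbation of $q$ in $T_c$. It is therefore connected, since character varieties with generic semisimple classes are connected \cite{HLR13}.

The group $\C^*$ acts with weight one on the symplectic form of the complex surface $H$. Along a fixed component of positive dimension, the tangent weights are thus $0$ and $1$. Such a component is a smooth curve which attracts a Zariski open subset of $H$, so there is at most one. The number of isolated fixed points is at most the total Betti number of $M_q$, which is bounded because $M\to T$ is of finite type. For $q\in\Omega$, the unitary points form a compact real surface, which must be the fixed curve. The general case follows by applying $\Phi_w$.
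\end{proof}

\section{Proof of Theorem \ref{theo1}}\label{section2}

\noindent
\textbf{Steps of the proof.}
\begin{enumerate}
\item We show that on $N_q$ the trace of a long positive word is exponentially small modulo traces of shorter words (Lemma \ref{contraction}).
\item The product formula, applied to a determinant of traces, then bounds the degree of an integral variation over $\Q(q)$ (Proposition \ref{bounded}).
\item We place the integral variations in finitely many families parametrized by torsion cosets (Lemma \ref{families}).
\item We check that each family has boundedly many members with given exponents.
\end{enumerate}

\noindent
\textbf{Roots of unity.} We use three known results.
\begin{itemize}
\item A cyclotomic integer whose conjugates have modulus at most $R$ is a sum of at most $L(R)$ roots of unity \cite{Lox72}.
\item The Zariski closure of a set of torsion points of a torus is a finite union of torsion cosets \cite{Lau84}.
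\item Suppose that a sequence of torsion points of a torsion coset $C$ eventually leaves every smaller torsion coset. Then its Galois orbits are equidistributed for the Haar measure on the unitary points of the union of the conjugates of $C$ \cite{Bil97}.
\end{itemize}

\medskip

For $q\in T_c^\circ$ and a positive word $\gamma$, we set
$$c_q(\gamma)=\inf_f\ \sup_{N_q}|t_\gamma-f|,$$
where $f$ runs through the complex linear combinations of traces of shorter positive words. As $|u_\gamma(q)|=1$, Lemmas \ref{triang} and \ref{structure} give
\begin{equation}\label{invariance}
c_{wq}(\gamma)=c_q(\gamma)\qquad(w\in W).
\end{equation}
Choosing $w$ with $wq\in\Omega$, we get $c_q(\gamma)\le r$.

\begin{lemm}\label{contraction}
For every compact set $B\subset T_c^\circ$, there are $A\ge r$ and $0<\theta<1$ such that $c_q(\gamma)\le A\theta^{|\gamma|}$ for all $q\in B$ and all positive words $\gamma$.
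\end{lemm}

\begin{proof}
Let $\xi_1,\dots,\xi_k$ be distinct points of the unit circle, and let $P=\prod(X-\xi_j)$. By Lagrange interpolation, there is a monic polynomial of degree $k-1$ whose modulus at every $\xi_j$ is
$$\Big(\sum_j|P'(\xi_j)|^{-1}\Big)^{-1}\le\frac1k\prod_j|P'(\xi_j)|^{1/k}\le1.$$
The last inequality is Hadamard's bound for the Vandermonde determinant. It is strict unless the $\xi_j$ form a regular polygon.

Let $i\in\{1,2\}$. We claim that every $q\in T_c^\circ$ has a $W$-translate in $\Omega$ at which the $\xi_{ij}$ do not form a regular polygon. We may assume that the closure of the alcove of $q$ contains $q_E$. Set $\alpha=e_{i1}-e_{i2}$, and choose $\beta$ among the $\beta_{i'j}$ with $(\alpha,\beta)\neq0$. Since $q_E(\alpha)\ne1=q_E(\beta)$, we have $\alpha\not\equiv\pm\beta$ modulo $\delta$, so $(\alpha,\beta)=\pm1$. The reflection $s_\beta$ fixes $q_E$. Hence $q$ and $s_\beta q$ both lie in $\Omega$, and at both points the $\xi_{ij}$ have the same cyclic order as at $q_E$. If both polygons were regular, we would have $q(\alpha)=q_E(\alpha)=(s_\beta q)(\alpha)$. But $(s_\beta q)(\alpha)=q(\alpha)q(\beta)^{\mp1}$ and $q(\beta)\neq1$. This proves the claim.

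By continuity and compactness, there is $0<\theta_1<1$ with the following property. For $q\in B$ and $i\in\{1,2\}$, there are a translate $q_i\in\Omega$ of $q$ and a monic polynomial $p_i$ of degree $k_i-1$ such that $\|p_i(g_i)\|\le\theta_1$ in every unitary representation over $q_i$.

Now cut $\gamma$ into $l=\lfloor|\gamma|/7\rfloor$ blocks of length $7$ and a remainder. A block contains $g_1^{k_1-1}$ or $g_2^{k_2-1}$, unless $r=3$ and it contains $(g_1g_2)^3$. In the latter case $c_q(\gamma)=0$, since the characteristic polynomial of $g_1g_2=g_3^{-1}$ is constant on $M_q$. Otherwise, for some $i$, the word $\gamma$ contains at least $l/2$ disjoint copies of $g_i^{k_i-1}$. Replacing them by $p_i(g_i)$ changes $t_\gamma$ by traces of shorter words. By \eqref{invariance}, we get $c_q(\gamma)=c_{q_i}(\gamma)\le r\theta_1^{l/2}$.
\end{proof}

\begin{prop}\label{bounded}
There is a constant $D_0$ such that $[\Q(q,x):\Q(q)]\le D_0$ for every integral variation $x\in M_q$ with $q$ non-resonant.
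\end{prop}

\begin{proof}
Suppose that the degree $h=[\Q(q,x):\Q(q)]$ tends to infinity along a sequence. After extraction, the points $q$ lie in a torsion coset $C$ and eventually leave every smaller one. No conjugate of $C$ is contained in a wall. By equidistribution, there is a compact set $B\subset T_c^\circ$ which eventually contains at least half of the conjugates of $q$. Let $A$ and $\theta$ be given by Lemma \ref{contraction}.

Fix an integer $m$, and take a term of the sequence with $h\ge m$. Let $Y\subset M_q$ be the set of the $h$ conjugates of $x$ over $\Q(q)$. Order the positive words by increasing length. Going through this list, retain a word whenever its trace on $Y$ is linearly independent of the traces already retained. Let $\gamma_1,\dots,\gamma_m$ be the first $m$ words retained. They exist, and
\begin{equation}\label{lengths}
i^{1/(2r^2)}-1\le|\gamma_i|\le mr^2.
\end{equation}
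Indeed, on $m$ distinct irreducible representations, $g_1$ and $g_2$ generate the algebra $\mathrm{Mat}_r(\C)^m$, which is then spanned by the positive words of length at most $mr^2$. For the lower bound, the traces of positive words of length at most $l$ are polynomials of degree at most $l$ in $2r^2$ matrix entries, so they span a space of dimension at most $(l+1)^{2r^2}$.

Choose $x_1,\dots,x_m\in Y$ such that the algebraic integer
$$\Delta=\det\big(t_{\gamma_i}(x_j)\big)$$
is not zero. Let $\tau$ run through the Galois group of a finite Galois extension of $\Q$ over which $q$ and $x$ are defined. We bound $|\tau\Delta|$ in two cases.

(i) Suppose that some $\tau x_j$ is not in $N_{\tau q}$. The set $\tau Y$ consists of $h$ distinct points of $K_{\tau q}$, of which at most $b$ lie outside $N_{\tau q}$. So this case concerns a proportion at most $mb/h$ of the $\tau$. By compactness of $K$ and \eqref{lengths}, we have $|\tau\Delta|\le R_m$, where $R_m\geq1$ depends only on $m$.

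(ii) Suppose that all the $\tau x_j$ are in $N_{\tau q}$. On $Y$, and hence on $\tau Y$, the trace of a word shorter than $\gamma_i$ is a linear combination of $t_{\gamma_1},\dots,t_{\gamma_{i-1}}$. Row operations give
$$|\tau\Delta|\le m!\prod_ic_{\tau q}(\gamma_i).$$
This is at most $m!A^m$, and at most $m!A^m\theta^{\sum|\gamma_i|}$ if $\tau q\in B$.

The average of $\log|\tau\Delta|$ is non-negative. Therefore
$$0\le\frac{mb}h\log R_m+\log(m!A^m)+\Big(\frac12-\frac{mb}h\Big)\sum_i|\gamma_i|\log\theta.$$
Letting $h$ tend to infinity and using \eqref{lengths}, we obtain
$$\frac12\log\frac1\theta\cdot\sum_{i=1}^m\big(i^{1/(2r^2)}-1\big)\le m\log(mA),$$
which is false for large $m$.
\end{proof}

We encode an effective $0$-cycle $Z$ of $\A^N$ by the form $\prod_{y\in Z}(X_0-\sum_ly_lX_l)$, where the points are counted with multiplicity. The way in which the next lemma combines the theorems of Loxton and Laurent goes back to Dvornicich and Zannier \cite{DZ07}.

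\begin{lemm}\label{families}
There are finitely many torsion cosets $C$ in tori $T\times(\C^*)^{N'}$, with projections $q:C\to T$, each with a morphism $z\mapsto Z_z$ to the effective $0$-cycles of some positive degree of $\A^N$, such that:
\begin{enumerate}
\item for every unitary $z\in C$, the cycle $Z_z$ is supported in $K_{q(z)}$;
\item the integral variations with non-resonant exponents are exactly the points of the cycles $Z_z$, where $z$ is a torsion point and $q(z)$ is non-resonant;
\item these $z$ are Zariski dense in $C$.
\end{enumerate}
\end{lemm}

\begin{proof}
To such an integral variation $x\in M_q$ we attach the cycle of its conjugates over $\Q(q)$. Its degree is at most $D_0$. The coefficients of its form are cyclotomic integers, with bounded conjugates because $K$ is compact. We write each of them, except the coefficient $1$ of the highest power of $X_0$, as a sum of boundedly many roots of unity.

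We sort the points $x$ into finitely many classes, according to the degree of the cycle and the number of terms in each sum. In a given class, we replace these roots of unity by variables. This gives a family of forms $P_z$, defined over $\Z$ and parametrized by a torus $T\times(\C^*)^{N'}$, and a torsion point $z(x)$ for each $x$. Let the $C$ be the irreducible components of the Zariski closure of the points $z(x)$. They are torsion cosets and satisfy (3).

Consider the condition that $P_z$ is the form of a cycle supported in $K_{q(z)}$. It is closed for the usual topology, and it holds at all conjugates of the $z(x)$. By equidistribution, it holds at all unitary points of $C$ and of its conjugates. These points are Zariski dense, so $P_z$ is the form of a cycle $Z_z$ for every $z\in C$, and (1) holds. If $z$ is torsion, the points of $Z_z$ have integral coordinates and all their conjugates lie in $K$. This gives (2).
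\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Let $C$ be one of the cosets of Lemma \ref{families}. The non-empty fibres of $q:C\to T$ are translates of an algebraic group, whose identity component we denote by $S$. Let $z\in C$ be a torsion point with $q(z)$ non-resonant. For the torsion points $z'$ of $zS$, the coordinates of the points of $Z_{z'}$ are algebraic integers with bounded conjugates. They have bounded degree by Proposition \ref{bounded}. So $Z_{z'}$ takes finitely many values, and $Z$ is constant on $zS$.

By (3), the morphism $Z$ factors through $C/S$. The fibres of $C/S\to T$ have bounded cardinality, and the theorem follows from (2).
\end{proof}

\section{Proof of Theorems \ref{theo2} and \ref{theo3}}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $\Sigma$ be the union of the torsion cosets $q(C)$. Every torsion point of $q(C)$ is the image of a torsion point of $C$, so the assertion follows from Lemma \ref{families}(2).
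\end{proof}

For the rest of this section, we assume that $q(C)=T$ for one of the cosets $C$, and we look for a contradiction.

\medskip
\noindent
\textbf{Geometric situation.} Summing the cycles over the fibres of the finite \'etale map $C/S\to T$, we obtain a morphism $q\mapsto Z_q$ from $T$ to the effective $0$-cycles of positive degree. The cycle $Z_q$ is supported in $M_q$ for all $q$, and in $K_q$ for all $q\in T_c$, resonant or not.

For $q\in T_c^\circ$, let $\mu(q)$ be the degree of the part of $Z_q$ supported in $N_q$. Over $\Omega$ the unitary points are open and closed in $K$. So $\mu$ is constant on each alcove of $\Omega$, and on every alcove by transport under the $\Phi_w$. We replace $Z$ by $\sum_w\Phi_{w*}Z$. Its fibres over $T_c$ still lie in $K$, by continuity, and $\mu$ is now a constant.

Let $\beta$ be a root with $0<\rk\beta<r$. For $q\in T_\beta$ on no other wall, consider the multiplicity in $Z_q$ of the unique reducible point, taken to be $0$ if there is none. This is a constructible function of $q$, and we denote its generic value by $e(\beta)$. We shall prove that $e(\beta)\ge\mu$, and that the sum of three suitable numbers $e(\beta)$ is at most $2\mu$.

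\begin{lemm}\label{collapse}
We have $e(\beta)\ge\mu$.
\end{lemm}

\begin{proof}
We first find an open piece $F$ of a wall of $T_c$, adjacent to $\Omega$, over each point of which there are only finitely many unitary representations.

If $\Omega\neq T_c^\circ$, we take for $F$ a piece of wall which has $\Omega$ on one side only. If $\Omega=T_c^\circ$, we take a piece of the wall $\xi_{31}=\xi_{32}$. By (b), in both cases a unitary point of $M$ over $F$ is reducible or lies over a point which is not separated. An irreducible factor of rank less than $r$ has positive index of rigidity. So has one of rank $r$ in which two eigenvalues have merged, since merging increases the dimension of the centralizer. Thus all the factors are rigid, and there are finitely many possibilities.

Consequently, when $q\in\Omega$ tends to a point of $F$, the surfaces $N_q$ accumulate on a finite set. Applying a suitable $\Phi_w$, we get the same property for $q$ tending from one side to any point $q_1$ of an open piece of $T_\beta\cap T_c$. We may assume that $q_1$ lies on no other wall.

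Suppose that one of the accumulation points is irreducible. Near it, the real locus of $M_q$ is a disc. For suitable $q$ this disc would contain a component of the compact surface $N_q$, which is impossible. Hence $N_q$ tends to the unique reducible point of $M_{q_1}$, whose multiplicity in $Z_{q_1}$ is therefore at least $\mu$. The points $q_1$ are Zariski dense in $T_\beta$.
\end{proof}

The next lemma is the usual change of signature along a Jantzen filtration.

\begin{lemm}\label{flip}
Let $q_0\in T_c$ be separated, and let $y=V'\oplus V''$ be a representation over $q_0$, where $V'$ and $V''$ are irreducible and unitary, of classes $\beta$ and $\delta-\beta$. Let $q_t=q_0\exp(tv)$, where no root vanishes on $v\in\mathrm{Lie}\,T_c$. Let $x(t)\in M_{q_t}$ be an analytic arc with $x(0)=y$, which is real for real $t$. Then $x(t)$ is unitary for all small $t>0$ or for all small $t<0$.
\end{lemm}

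\begin{proof}
For small $t\ne0$, the point $q_t$ is non-resonant and $x(t)$ is irreducible. The field of convergent Laurent series has trivial Brauer group, so the arc comes from an absolutely irreducible representation over this field. It has stable $\C\{t\}$-lattices. It also has an invariant Hermitian form $H$, for the conjugation which fixes $t$.

Let $L$ be maximal among the stable lattices on which $H$ is integral, and let $L^*$ be its dual. Then $tL^*\subset L$. Indeed, if the least $l$ with $t^lL^*\subset L$ were at least $2$, the lattice $L+t^{l-1}L^*$ would contradict maximality. The forms $H$ and $tH$ induce non-degenerate invariant forms on $L/tL^*$ and on $L^*/L$. The composition factors of these two quotients, taken together, are $V'$ and $V''$.

If both quotients are non-zero, the two induced forms are definite. Then $H$ is definite for one sign of $t$, as required.

Otherwise $L/tL$ carries a non-degenerate invariant form. Since $\delta$ is primitive, $V'$ and $V''$ are not isomorphic. They are unitary, so an irreducible subrepresentation of $L/tL$ cannot be isotropic. Hence $L/tL=V'\oplus V''$. In an adapted basis of $L$, both off-diagonal blocks are divisible by $t$, and the first diagonal block is a representation over $\C[t]/(t^2)$. In it, $g_i$ is annihilated by $\prod_j(X-\xi_{ij}(q_t))$, so it is diagonalizable with the same multiplicities as in $V'$. Taking determinants in $g_1g_2g_3=1$ gives $q_t(\beta)\equiv1$ modulo $t^2$, contrary to the choice of $v$.
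\end{proof}

For a subset $J\subset\Z/k_i$, we set $\beta_{i,J}=\sum_{j\in J}\beta_{ij}$. This is a root if and only if $J$ is an \emph{interval}, that is, a non-empty proper set of consecutive residues.

\begin{lemm}\label{three}
Let $J_i\subset\Z/k_i$ be an interval for $i=1,2,3$. There is $q_0\in T_c$, arbitrarily close to $q_E$, over which there exist irreducible unitary representations of the six classes $\beta_{i,J_i}$ and $\delta-\beta_{i,J_i}$.
\end{lemm}

\begin{proof}
Suppose that each $\Z/k_i$ is partitioned into intervals, and that each interval is realized by an irreducible unitary representation over a point $q$ close to $q_E$. This holds at $q_E$ for the partitions into points. It suffices to show that two adjacent intervals whose union is an interval can be merged, at the cost of an arbitrarily small change of $q$.

Let $V'$ and $V''$ be the two representations, of classes $\beta'$ and $\beta''$. By the description of the coordinates near $q_E$, there is $v\in\mathrm{Lie}\,T_c$ on which $\beta'$ does not vanish, while $\beta'+\beta''$ and the classes of all other intervals do. By (b), the representations attached to the other intervals persist over $q\exp(sv)$ for small $s$.

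Consider the manifold of quadruples $(s,g_1,g_2,g_3)$, where the $g_i$ are unitary matrices with the eigenvalues given by $q\exp(sv)$ and the multiplicities given by $\beta'+\beta''$. The map $g_1g_2g_3$ to the special unitary group is a submersion at $V'\oplus V''$. Indeed, for fixed $s$ the cokernel of its differential has dimension one and is detected by the trace on $V'$, and the $s$-direction changes $q(\beta')$. The solutions of $g_1g_2g_3=1$ therefore form a manifold, whose tangent space contains all skew-Hermitian parabolic cocycles.

Since $(\beta',\beta'')=-1$, there is a parabolic cocycle $\eta$ with values in $\Hom(V'',V')$ which is not a coboundary. Take a smooth curve of solutions tangent to $\eta-\eta^*$. Its points are irreducible for small non-zero values of the parameter. Otherwise a sequence of invariant orthogonal projectors would tend to the projector onto $V'$, and their first-order variation would express $\eta$ as a coboundary.
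\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
We keep the assumption $q(C)=T$.

\medskip
\noindent
(Step 1) We show that $\mu=0$ and that $e(\beta_{i,J})=0$ for every interval $J$. Choose intervals $J_1,J_2,J_3$. Let $q_0$ be given by Lemma \ref{three}, and let $y_1,y_2,y_3$ be the three corresponding reducible representations of class $\delta$. They are distinct. By (b), $y_i$ is a limit of reducible points over general points of the wall of $\beta_{i,J_i}$. So its multiplicity in $Z_{q_0}$ is at least $e(\beta_{i,J_i})$.

Let $q_t$ be as in Lemma \ref{flip}. The points of $Z_{q_t}$ are given by convergent Puiseux series. All their determinations are real for both signs of $t$, for a linear real structure on $\A^N$. Hence no fractional exponent occurs, and $Z_{q_t}$ is a sum of analytic arcs.

For small real $t\ne0$ we have $q_t\in\Omega$, as $q_0$ is close to $q_E$. So exactly $\mu$ of the arcs are unitary for small $t>0$, and exactly $\mu$ for small $t<0$. By Lemma \ref{flip}, every arc through one of the $y_i$ belongs to one of these two sets. With Lemma \ref{collapse}, this gives
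$$3\mu\le e(\beta_{1,J_1})+e(\beta_{2,J_2})+e(\beta_{3,J_3})\le2\mu.$$
All these numbers are therefore zero.

\medskip
\noindent
(Step 2) We show that $e(\beta)=0$ for every wall through $q_E$. Since $q_E$ is separated, such a wall is defined by a root with $0<\rk\beta<r$. Suppose that $e(\beta)>0$. Over a general point of $T_\beta\cap T_c$ there are then variations of classes $\beta$ and $\delta-\beta$. By compactness, there are also such variations over $q_E$.

A variation over $q_E$ is unitary, because its pull-back to the elliptic curve $\C/\Z^2$ is a sum of variations of rank one. Thus $\beta$ and $\delta-\beta$ are sums of classes $\beta_{ij}$. In a relation $\sum n_{ij}\beta_{ij}=\delta$ with integers $n_{ij}\ge0$, pairing with the $\beta_{ij}$ shows that $n_{ij}$ does not depend on $j$. So the $n_{ij}$ equal $1$ for one value of $i$ and $0$ for the others. Hence $\beta=\beta_{i,J}$ for an interval $J$, which contradicts Step 1.

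\medskip
\noindent
(Step 3) Choose a small $a\in\mathrm{Lie}\,T_c$ on which no root vanishes, and a general path $a(s)$ from $a$ to $-a$ in a small ball. Set $q(s)=q_E\exp a(s)$. This path meets only the walls through $q_E$, and meets them at general points. Choose a continuous path $x(s)$ in the support of $Z_{q(s)}$. By Step 2, every $x(s)$ is irreducible. Its end points are not unitary, since $\mu=0$. Hence $d(x(s))>0$ at both ends.

All the points of $Z_{q_E}$ are unitary, so $d(x(s))$ is uniformly small by Lemma \ref{degree}(i). By Lemma \ref{degree}(ii), there is a bounded $m\in\Lambda$, independent of $s$, such that
$$\exp\big(2\pi\sqrt{-1}\,d(x(s))\big)=q_E(m)\cdot(\exp a(s))(m).$$
The number $q_E(m)$ is an $r$-th root of unity. If the ball is small enough, it must equal $1$, and $d(x(s))$ is then a linear function of $a(s)$. It cannot be positive both at $a$ and at $-a$. This contradiction proves that $\Sigma\ne T$.

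Finally, each wall and each component of $\Sigma$ lies in the kernel of a non-trivial character of $T$, which gives the second assertion.
\end{proof}

\begin{rema}
For $r=3$, every local system whose local monodromy has a repeated eigenvalue is resonant. So Theorem \ref{theo3} applies to all integral variations of rank three on $U$: their local eigenvalues lie in a proper closed subset of $T$. As $M\to T$ is dominant, we obtain the non-density stated in the introduction.
\end{rema}

\begin{rema}
We have not counted the integral variations with resonant exponents, and we have not treated negative index of rigidity. The proof of Lemma \ref{triang} works for any spectral type and any number of singular points. The rest of the argument uses index zero, notably in the transitivity of $W$ on the alcoves and in the finiteness of $K_q\setminus N_q$.
\end{rema}

\backmatter
\end{document}
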